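# A betting proof of the lower bound for online Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a half-page proof of the Conlon–Fox–Grinshpun–He lower bound for online Ramsey numbers, for all values of the parameters. Painter follows an explicit deterministic rule, and the analysis consists of one averaging inequality and one exchange argument. In an independent second part, we improve the diagonal bound from $2^{(2-\sqrt2)n-O(1)}$ to $2^{2n/3-o(n)}$.

## 1. Introduction

In the online Ramsey game, Builder draws one new edge per turn on an infinite vertex set, and Painter immediately colours it red or blue. The *online Ramsey number* $\tilde r(m,n)$ is the least number of turns in which Builder can force a red $K_m$ or a blue $K_n$.

Let $m,n,N\ge1$, $0\le c\le m/2$ and $0\le d\le n/2$ be integers, and let $0<p<1$. Put
$$k=\binom m2-c(c-1),\qquad \ell=\binom n2-d(d-1).$$
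The main theorem of Conlon, Fox, Grinshpun and He is the following.

**Theorem 1** ([4, Theorem 1]). *If $p^k(2N)^{m-c}+(1-p)^\ell(2N)^{n-d}\le\frac12$, then $\tilde r(m,n)>N$.*

Taking $p=\frac12$ and $c=d=\lfloor(1-1/\sqrt2)n\rfloor$ gives $\tilde r(n,n)\ge2^{(2-\sqrt2)n-O(1)}$. To my knowledge this is the best previously known diagonal bound. For fixed large $m$, the off-diagonal consequence has since been superseded by Bradač's lower bound on ordinary Ramsey numbers [3].

### Earlier proofs

The proof in [4] lets Painter play randomly and weights each vertex set by its conditional probability of becoming a clique. It introduces a two-parameter family of restricted sums of these weights and splits each sum according to a critical time. It then derives and solves a recursion between sets of different sizes.

Alweiss, Ben Hamida, He and Moreira [2, §4] adapted this argument to the problem of finding cliques in a random graph by edge queries, using matchings in place of vertex covers. Csóka and Pongrácz [5], building on Feige and Ferster [7], reproved the bound of [2] by choosing an extremal matching. Their theorem is asymptotic and concerns a random graph of density $\frac12$.

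### What is new

Section 2 gives a short deterministic proof of the following slight strengthening of Theorem 1.

**Theorem 2.** *We have $\tilde r(m,n)>N$ whenever*
$$\binom Nc\binom{2N}{m-2c}p^k+\binom Nd\binom{2N}{n-2d}(1-p)^\ell<1. \tag{1}$$

Theorem 1 follows in full, because $\binom Nc\binom{2N}{m-2c}\le(2N)^{m-c}$, and likewise for $n$ and $d$. The proof uses no probability, no recursion and no outside result. Section 3 credits its ingredients and compares it with the earlier proofs.

Section 4 is not needed for Theorem 1. It uses a different argument, without matchings, to improve the diagonal exponent.

**Theorem 3.** *There is an absolute constant $A$ with the following property. Suppose that Builder draws $N$ edges on a set of $v\le2N$ vertices, and Painter colours them by independent fair coin flips. If*
$$n\ge\log_2v+\tfrac12\log_2N+A\sqrt{n\ln n}, \tag{2}$$
*then the probability of a monochromatic $K_n$ tends to $0$ as $n\to\infty$, uniformly in $v$, $N$ and Builder's strategy. In particular,*
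$$\tilde r(n,n)\ge2^{2n/3-O(\sqrt{n\log n})}.$$

The exponent $2/3$ is the one conjectured for a random Painter in [4, Conjecture 7(a)].

## 2. Proof of Theorem 2

Let $e_1,\dots,e_N$ be Builder's edges in the order drawn. Number the vertices in order of first use, so that all these edges lie in $[2N]=\{1,\dots,2N\}$.

**Painter's strategy.** Painter acts as a bookmaker for imaginary gamblers. There is one *red gambler* for each pair $(S,T)$, where $S\subseteq[2N]$ is a set of $m-2c$ vertices and $T\subseteq[N]$ is a set of $c$ turns. He starts with capital $p^k$. When $e_t$ is drawn, he stakes all his capital on red if
$$e_t\subseteq S\cup\bigcup_{i\in T,\ i\le t}e_i,$$
and otherwise he *skips* $e_t$. A winning stake is multiplied by $1/p$, and a losing stake is lost. Blue gamblers are defined in the same way, with $n,d,\ell,1-p$ in place of $m,c,k,p$.

If the stakes on red and blue total $R$ and $B$, Painter must pay out either $R/p$ or $B/(1-p)$. She picks the cheaper colour. Since
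$$\min\Big\{\frac Rp,\frac B{1-p}\Big\}\le p\cdot\frac Rp+(1-p)\cdot\frac B{1-p}=R+B,$$
the gamblers' total capital never increases. It starts at the left side of (1), so every gambler's capital stays below $1$.

**A clique makes some gambler rich.** Suppose that a red $m$-clique $K$ appears; the blue case is identical. Among the $c$-edge matchings $M=\{e_i:i\in T\}$ in $K$, choose one minimizing $\sum_{i\in T}2^i$. Let $S$ be the set of unmatched vertices of $K$.

The gambler $(S,T)$ bets only on edges of $K$, so he wins every bet. He skips an edge of $K$ only if it is drawn before some edge of $M$ that it meets. In particular, he skips no edge of $M$. Moreover:

- *He skips no edge of $K$ that meets $S$.* Such a skipped edge would meet exactly one edge of $M$ and precede it. Exchanging the two would lower the sum.

- *He skips at most two of the four edges joining any two edges $e_s,e_t\in M$, where $s<t$.* Any three of the four include two disjoint edges $e_i,e_j$. If both are skipped, then $i,j<t$, so $2^i+2^j<2^t$. Replacing $e_s,e_t$ by $e_i,e_j$ would lower the sum.

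So he skips at most $2\binom c2=c(c-1)$ edges of $K$ and wins at least $k$ bets. His capital reaches $p^k\cdot p^{-k}=1$, a contradiction. ∎

## 3. Credit and comparison

The ingredients have the following sources.

- Playing so that a potential does not increase is the method of Erdős and Selfridge [6]. The same method motivates the weights in [4].
- Describing a vertex set by some matching edges and the leftover vertices appears in the work of Feige, Gamarnik, Neeman, Rácz and Tetali [8].
- The minimal matching and its two exchanges are due to Csóka and Pongrácz [5, §2], whose "critical" edges are our skipped edges. They in turn credit an idea in [2, Lemma 13].

The contribution of Section 2 is to combine these into a single deterministic potential, indexed by the descriptions $(S,T)$.

In [4] and [2] the weights are indexed by vertex sets, and a set enters the relevant sum only once enough of its edges have been drawn. Controlling this inflow of weight is what requires the critical times, the auxiliary sums and the recursion. Here the index set is fixed before the game starts, because turn numbers can be listed before the edges are known. Nothing ever enters the sum, so all three steps disappear.

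Compared with [5], only the exchange argument remains. The analysis of an adaptive algorithm on a random graph is replaced by one inequality between $R$ and $B$. This gives the exact bound for every $p$, together with an explicit strategy.

The random-Painter form of Theorem 1 in [4] also follows. If Painter colours each edge red independently with probability $p$, then every bet is fair and the expected total capital is constant. By Markov's inequality, the left side of (1) bounds the probability that Builder wins within $N$ turns.

## 4. Going further: proof of Theorem 3

By symmetry it suffices to consider red cliques. We may assume that Builder is deterministic and that $n$ is large. Sample the red graph $G\sim G(v,\frac12)$ in advance, so that each turn reveals one pair. Put
$$s=\lceil\sqrt{n\ln n}\,\rceil,\qquad q=\lceil\log_2v\rceil,\qquad r=n-q,\qquad w=2s\sqrt N,\qquad h=\log_2w.$$
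Condition (2) gives $v\le2^n$ and $N\le4^n$, and $v\le2N$ gives $q\le2h$. Hence, for large $n$,
$$r-h\ge As/2,\qquad n=q+r\le2h+r\le3r. \tag{3}$$
All implied constants below are absolute and independent of $A$.

We will stop the game when $q$ vertices of the eventual clique lie in one of a few sets of size at most $w$, while the other $r$ vertices span few drawn edges. There are then about $2^{h^2/2}$ candidates for the clique. Each succeeds with probability about $2^{-r^2/2}$.

### 4.1 Two facts about the random graph

The counting in part (b) below follows the method of Alon and Rödl [1]. We use Hoeffding's inequality [9]: a sum of at most $L$ independent fair bits exceeds $(\frac12+\varepsilon)L$ with probability at most $e^{-2\varepsilon^2L}$.

**Lemma 4.**

*(a) With probability $1-o(1)$, every $q$-set has fewer than $n^2$ common neighbours in $G$.*

*(b) Let $X$ be the largest number of $q$-cliques of $G$ inside any set of at most $w$ vertices. Then $\mathbb EX\le2^{h^2/2+O(n\log n)}$.*

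*Proof.* (a) Since $v\le2^q\le2^n$, the probability of failure is at most
$$v^q\binom v{n^2}2^{-qn^2}\le\frac{2^{n^2}}{(n^2)!}=o(1).$$

(b) Let $\rho=\frac12+\frac2n$. Call a vertex *heavy* for a set $U$ if it has more than $\rho|U|$ neighbours in $U$.

Fix a set $U$ of size $u\ge n^5$ and a set $Y$ of size $n^4$. If every vertex of $Y$ is heavy for $U$, then the number of edges between $Y$ and $U\setminus Y$ exceeds
$$n^4(\rho u-n^4)\ge\big(\tfrac12+\tfrac1n\big)n^4u.$$
By Hoeffding's inequality this has probability at most $e^{-2n^2u}$. For each $u$ there are at most $v^{2u}\le2^{2nu}$ pairs $(U,Y)$. Summing over $u$, we see that outside an event of probability at most $2^{-n^2}$, every set of size at least $n^5$ has fewer than $n^4$ heavy vertices. Since always $X\le v^q\le2^{n^2}$, the exceptional event contributes at most $1$ to $\mathbb EX$.

Now assume that this event does not occur, and let $|W|\le w$. Choose the vertices of a clique in $W$ one at a time. At each step the candidates form the set $U$ of common neighbours in $W$ of the vertices already chosen. At most $n^5$ candidates are heavy for $U$, whatever the size of $U$. Choosing any other candidate multiplies $|U|$ by at most $\rho$, so the $(j+1)$th such choice has at most $w\rho^j$ options.

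There are $2^q$ ways to decide which steps choose heavy vertices. Therefore $W$ contains at most
$$2^qn^{5q}\max_{0\le j\le q}w^j\rho^{\binom j2}\le2^{O(n\log n)}\max_j2^{hj-j^2/2}\le2^{h^2/2+O(n\log n)}$$
cliques of size $q$. Here we used $(2\rho)^{\binom j2}\le e^{2n}$. ∎

### 4.2 When to stop

When an edge is drawn, direct it towards the endpoint of larger current degree in Builder's graph, breaking ties by a fixed rule. The $i$th out-neighbour of any vertex then has degree at least $i$. So every out-degree $D$ satisfies $1+\dots+D\le2N$, and hence $D\le2\sqrt N$.

For a sequence $Z$ of $s$ vertices, let $W_t(Z)$ be the union of their out-neighbourhoods after turn $t$. Then $|W_t(Z)|\le w$, and $W_t(Z)$ gains at most one vertex per turn.

**Lemma 5.** *If Builder draws all the edges of an $n$-set $K$, then there are $Z$ and $t$ such that $Q=K\cap W_t(Z)$ has exactly $q$ vertices and at most $sr$ edges inside $K\setminus Q$ have been drawn by turn $t$.*

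*Proof.* Let $K'$ consist of the vertices of $K$ that eventually have at least $s$ in-neighbours in $K$. The other vertices form a tournament with all in-degrees below $s$, so there are fewer than $2s$ of them. By (3), $|K'|\ge n-2s\ge q$.

Choose the $s$ entries of $Z$ independently and uniformly from $K$. For $x\in K'$, the probability that $Z$ misses the first $s$ in-neighbours of $x$ in $K$ is
$$(1-s/n)^s<e^{-s^2/n}\le1/n.$$
So we can fix a $Z$ that meets this set of in-neighbours for every $x\in K'$.

Then $K'\subseteq W_N(Z)$, so $|K\cap W_t(Z)|=q$ for some $t$. At that time every vertex of $K\setminus Q$ has fewer than $s$ in-neighbours in $K$, since otherwise it would belong to $W_t(Z)$. Thus at most $sr$ edges inside $K\setminus Q$ have been drawn. ∎

### 4.3 The union bound

Fix a sequence $Z$ of $s$ vertices, a turn $t$ and a $q$-set $Q$. Call the triple $(Z,t,Q)$ *live* if $Q\subseteq W_t(Z)$, the set $Q$ is a clique of $G$, and $Q$ has fewer than $n^2$ common neighbours in $G$. There are at most $v^sNX$ live triples.

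Call a live triple *successful* if the common neighbourhood of $Q$ contains an $r$-clique of $G$ with at most $sr$ edges drawn by turn $t$. By Lemma 5, if Builder makes a red $K_n$, then either some triple is successful or the event in Lemma 4(a) fails.

For a fixed triple, reveal the first $t$ turns and then all pairs that meet $Q$. This determines whether the triple is live, and it determines the common neighbourhood of $Q$. The unrevealed pairs are still independent and fair.

If the triple is live, its common neighbourhood has at most $n^{2r}$ subsets of size $r$. Each such subset with at most $sr$ drawn edges has at least $\binom r2-sr$ unrevealed pairs. So the conditional probability of success is at most $n^{2r}2^{-\binom r2+sr}$.

Summing over all triples and using Lemma 4, we obtain
$$\Pr(\text{Builder makes a red }K_n)\le o(1)+v^sN\,(\mathbb EX)\,n^{2r}2^{-\binom r2+sr}\le o(1)+2^{-(r^2-h^2)/2+O(sn)}.$$
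By (3), $r^2-h^2\ge(r-h)r\ge Asn/6$. So the probability tends to $0$ if $A$ is a large enough constant.

Finally, any game of $N$ turns can be played on $v=2N$ vertices. Builder therefore cannot force a monochromatic $K_n$ when $\frac32\log_2N\le n-1-A\sqrt{n\ln n}$. This gives the stated bound on $\tilde r(n,n)$. ∎

**Sharpness.** For $1\le\delta<2$, an algorithm of [8] finds a clique of size $(1+\delta/2-o(1))\log_2v$ in $G(v,\frac12)$ using $v^\delta$ adaptive queries. Theorem 3 shows that the constant $1+\delta/2$ is optimal, which answers a question in [8]. The case $\delta=1$ of that algorithm shows that a random Painter cannot achieve an exponent larger than $2/3$.
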